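\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\allowdisplaybreaks[1]
\title[Li-Yau estimates from Harnack inequalities]{Li-Yau estimates from Harnack inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that the parabolic Harnack inequality, with an arbitrary constant, implies a differential Harnack inequality of Li-Yau type. Positive solutions of homogeneous uniformly parabolic equations with measurable, time-independent coefficients satisfy $\partial_t\log u\geq-\beta/t$. A complete noncompact Riemannian or sub-Riemannian manifold satisfies the local Li-Yau gradient estimate, with some constants, if and only if it satisfies volume doubling, the Poincar\'e inequality, and the Cheng-Yau estimate for harmonic functions. For H\"ormander vector fields of any step, the Li-Yau estimate holds with every coefficient $\alpha>1$. As an application, we obtain $|\nabla P_tf|\leq CP_t|\nabla f|$ on every Carnot group. The main idea is to apply the Harnack inequality to differences of a solution and its time translates.
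\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The parabolic Harnack inequality comes in two forms. The first is due to Moser~\cite{Mos} and, in nondivergence form, to Krylov and Safonov~\cite{KS}. It bounds a positive solution by a constant multiple of its value at a later time, and it asks nothing of the coefficients beyond ellipticity. Grigor'yan~\cite{Gri} and Saloff-Coste~\cite{SC92} showed that on a manifold it is equivalent to volume doubling together with the Poincar\'e inequality.

The second form is differential. Write $Q_r(x,t)=B_r(x)\times(t-r^2,t]$. Li and Yau~\cite{LY} proved that on a complete manifold with nonnegative Ricci curvature, every positive solution of $u_t=\Delta u$ on $Q_r(x,t)$ satisfies
\begin{equation}\label{eq:LY}
 \frac{|\nabla u|^2}{u^2}-\alpha\frac{u_t}{u}\leq\frac{\beta}{r^2}
 \quad\text{at }(x,t),
\end{equation}
for every $\alpha>1$, with $\beta=\beta(n,\alpha)$. For a global solution one may take $r=\sqrt t$. Integrating \eqref{eq:LY} along curves gives the first form.

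Extensions of \eqref{eq:LY} have generally relied on some version of curvature. Integral and Kato conditions on the Ricci tensor are used in~\cite{ZZ,Car}. Cao and Yau~\cite{CaoYau} treated sums of squares of vector fields of step two. Baudoin and Garofalo~\cite{BG} introduced a curvature-dimension inequality that covers Carnot groups of step two, and higher steps are considered in~\cite{CCL} under a hypothesis of the same kind.

Andrews, Hauer, and Slegers~\cite{AHS} reversed the usual order of argument. They compare the solution at two points and obtain the differential inequality as the points merge. Jeffres and Li~\cite{JL} carried this out for viscosity solutions of nonlinear equations, including $u_t=F(D^2u)$ with $F$ homogeneous. That passage to the limit needs a Harnack constant that tends to one. The constants of Moser and Krylov-Safonov do not, and their inequalities appear to give nothing in the limit.

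In this paper we prove that they nevertheless imply the differential inequality. We begin with the equations
\begin{equation}\label{eq:div}
 u_t=\dv A(x,Du)
\end{equation}
and
\begin{equation}\label{eq:nondiv}
 u_t=F(x,D^2u).
\end{equation}
Both $A$ and $F$ are measurable in $x$ and positively homogeneous of degree one in the second variable. For constants $0<\lambda\leq\Lambda$, we assume
\begin{gather*}
 \langle A(x,p)-A(x,q),p-q\rangle\geq\lambda|p-q|^2,
 \qquad |A(x,p)-A(x,q)|\leq\Lambda|p-q|,\\
 \lambda\tr Y\leq F(x,X+Y)-F(x,X)\leq\Lambda\tr Y
 \quad\text{for }Y\geq0.
\end{gather*}
Linear equations with measurable coefficients are included. The solution classes are specified in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:rough}
There are positive constants $\beta,C,\vartheta$, depending only on $n,\lambda,\Lambda$, with the following property. Let $u$ be a positive solution of \eqref{eq:div} or \eqref{eq:nondiv} on $\Omega\times(0,T)$, where $\Omega\subset\R^n$ is open. For $x\in\Omega$ and $R=\dist(x,\partial\Omega)$, the function $t\mapsto t^\beta e^{\beta t/R^2}u(x,t)$ is nondecreasing. In other words,
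\begin{equation}\label{eq:time-LY}
 \frac{u_t}{u}\geq-\frac{\beta}{t}-\frac{\beta}{R^2}.
\end{equation}
If $\Omega=\R^n$, then for $x,y\in\R^n$ and $0<s<t<T$,
\begin{equation}\label{eq:rough-harnack}
 u(x,t)\geq u(y,s)\left(\frac st\right)^{\beta}
 \exp\bigl(-C\xi^\vartheta-C\xi^2\bigr),
 \qquad \xi=\frac{|x-y|}{\sqrt{t-s}}.
\end{equation}
\end{theorem}

No growth condition is imposed. As in the inequalities of~\cite{LY,JL}, there is no constant factor in front of \eqref{eq:rough-harnack}. A pointwise gradient term cannot be added to \eqref{eq:time-LY}, because solutions need not be Lipschitz in $x$. For coefficients independent of $x$, the constants in~\cite{JL} are explicit and better than ours.

We next consider linear equations on manifolds. Let $M$ be a connected noncompact manifold with a smooth positive measure $\mu$. Let $\nabla$ be the gradient of a Riemannian metric, or the horizontal gradient of a smooth bracket-generating sub-Riemannian structure. We assume that the associated distance $d$ is complete. Set $L=\dv_\mu\nabla$, and let $P_t$ and $p_t(x,y)$ be its heat semigroup and heat kernel. Consider the following conditions, each required for all balls $B=B_r(x)$:
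\begin{gather}
 \mu(B_{2r}(x))\leq C\mu(B_r(x)),\tag{D}\label{D}\\
 \int_B|f-f_B|^2\,d\mu\leq Cr^2\int_B|\nabla f|^2\,d\mu,\tag{P}\label{P}\\
 |\nabla h(x)|\leq\frac Cr\,h(x)\quad\text{if }h>0\text{ and }Lh=0\text{ in }B.\tag{CY}\label{CY}
\end{gather}
Here $f_B$ is the mean of $f$ on $B$. The last condition is the estimate of Cheng and Yau~\cite{ChengYau}.

\begin{theorem}\label{thm:kernel}
Let $p_t$ be the heat kernel of $L$ on a manifold satisfying \eqref{D} and \eqref{P}, or of $\dv(a(x)D)$ on $\R^n$, where $a$ is symmetric and measurable and $\lambda I\leq a\leq\Lambda I$. Then there are $c,C>0$ such that, for all $x,y$ and $t>0$,
\begin{equation}\label{eq:kernel}
 c\,\frac{d(x,y)^2}{t^2}-\frac Ct
 \leq\partial_t\log p_t(x,y)
 \leq C\,\frac{d(x,y)^2}{t^2}+\frac Ct.
\end{equation}
\end{theorem}

Gaussian upper bounds for $|\partial_tp_t|$ are classical; see~\cite{Dav}. They do not give either half of \eqref{eq:kernel}, since the upper and lower Gaussian bounds have different exponents.

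The next theorem identifies the manifolds on which the full estimate \eqref{eq:LY} holds. It is the counterpart, for the Li-Yau inequality, of the theorem of Grigor'yan and Saloff-Coste.

\begin{theorem}\label{thm:char}
The following statements are equivalent.
\begin{enumerate}
\item[(i)] There are $\alpha,\beta>0$ such that \eqref{eq:LY} holds for every cylinder $Q_r(x,t)$ and every positive solution of $u_t=Lu$ on it.
\item[(ii)] Conditions \eqref{D}, \eqref{P}, and \eqref{CY} hold.
\item[(iii)] Conditions \eqref{D} and \eqref{P} hold, and there is $C$ such that
\begin{equation}\label{eq:BE}
 |\nabla P_tf|\leq CP_t|\nabla f|
 \quad\text{for all }f\in C_c^\infty(M)\text{ and }t>0.
\end{equation}
\end{enumerate}
\end{theorem}

The closest earlier result is due to Coulhon, Jiang, Koskela, and Sikora~\cite{CJKS}. Under \eqref{D} and \eqref{P}, they showed that the Lipschitz estimate for harmonic functions is equivalent to a Gaussian upper bound for $|\nabla p_t|$, and to $|\nabla P_tf|^2\leq CP_{ct}|\nabla f|^2$. Their theorem supplies the implication from (iii) to (ii). The new implications are from (ii) to (i) and (iii). In view of the gradient bounds in~\cite{SC90,Dun}, they apply to every noncompact connected Lie group of polynomial growth with a left-invariant sub-Laplacian. They also apply to every noncompact normal cover of a closed Riemannian manifold whose deck group has polynomial growth.

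In the subelliptic setting we recover the whole range $\alpha>1$. Let $X_1,\ldots,X_m$ be smooth vector fields on a manifold that satisfy H\"ormander's condition, and let $b_i$ be smooth functions. Set
\begin{equation}\label{eq:hormander}
 L=\sum_iX_i^2+\sum_ib_iX_i,\qquad |\nabla u|^2=\sum_i(X_iu)^2,
\end{equation}
and use the Carnot-Carath\'eodory distance.

\begin{theorem}\label{thm:hormander}
For every compact set $\mathcal K$ and every $\alpha>1$, there are $r_0,\beta>0$ such that \eqref{eq:LY} holds whenever $x\in\mathcal K$, $r\leq r_0$, and $u$ is a positive solution of $u_t=Lu$ on $Q_r(x,t)$.
\end{theorem}

There is no restriction on the step or on the structure of the brackets.

\begin{corollary}\label{cor:carnot}
Let $\G$ be a Carnot group of any step, with its sub-Laplacian. For every $\alpha>1$ there is $\beta$ such that all positive solutions of the heat equation on $\G\times(0,T)$ satisfy
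\[
 \frac{|\nabla u|^2}{u^2}-\alpha\frac{u_t}{u}\leq\frac\beta t,
 \qquad
 u(x,t)\geq u(y,s)\left(\frac st\right)^{\beta/\alpha}
 \exp\!\left(-\frac{\alpha d(x,y)^2}{4(t-s)}\right)
\]
for $x,y\in\G$ and $0<s<t<T$. Moreover, \eqref{eq:BE} holds on $\G$.
\end{corollary}

The solutions $e^{kx_1+k^2t}$, with $x_1$ a horizontal coordinate, exclude $\alpha<1$. We do not treat $\alpha=1$, and our values of $\beta$ are not optimal. Inequality \eqref{eq:BE} was proved on the Heisenberg group by H.-Q.~Li~\cite{Li}, after the weaker versions with exponent $p>1$ of Driver and Melcher~\cite{DM}. Other proofs are given in~\cite{BBBC}, and Eldredge~\cite{Eld} extended it to H-type groups. Melcher~\cite{Mel} proved the versions with $p>1$ on all Carnot groups. To our knowledge, both \eqref{eq:LY} and \eqref{eq:BE} were open for general Carnot groups.

The proofs rest on two observations. Suppose first that $u_t/u$ is close to a negative local minimum $-b$. Then $u_t+(1+\eta)bu$ is a nonnegative solution that is small at one point. By the Harnack inequality it is small at earlier times as well. This forces $u$ to grow backward in time faster than the Harnack inequality allows. In terms of difference quotients, the argument involves only differences of two solutions, so it applies to nonlinear equations. Second, for a linear equation, once $u_t+bu$ is known to be a nonnegative solution, every estimate for such solutions applies to it. Integration in time then removes the time lag from the usual gradient estimate.

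The first observation has a qualitative ancestor. Comparison of a solution with its translates was used by Margulis~\cite{Mar}, Kor\'anyi and Taylor~\cite{KT}, and Pinchover~\cite{Pin} to identify minimal positive solutions. Lin and Zhang~\cite{LZ} used the positivity of successive time derivatives to represent ancient solutions. For equations homogeneous of degree different from one, bounds such as \eqref{eq:time-LY} follow by scaling~\cite{BC}, but that argument degenerates in degree one.

Section~\ref{sec:prelim} collects the known estimates that we use. Section~\ref{sec:time} proves monotonicity in time and Theorem~\ref{thm:rough}. Section~\ref{sec:kernel} treats the heat kernel. Section~\ref{sec:gradient} proves Theorem~\ref{thm:char}, and Section~\ref{sec:hormander} deals with H\"ormander vector fields.

\section{Preliminaries}\label{sec:prelim}

We write $S_\delta w(x,t)=w(x,t-\delta)$. If $z'\in Q_\rho(z)$, then $Q_{\rho'}(z')\subset Q_{\rho+\rho'}(z)$. The letters $c,C$ denote positive constants that depend only on the constants in the hypotheses.

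\subsection{Harnack inequalities}

By the parabolic Harnack inequality we mean the estimate
\begin{equation}\label{eq:PHI}
 w\leq Hw(y,s)\quad\text{on }
 B_{\rho/2}(y)\times\left[s-\tfrac34\rho^2,\,s-\tfrac14\rho^2\right]
\end{equation}
for nonnegative solutions $w$ on $Q_\rho(y,s)$, where $H\geq1$. If it holds at all scales, the usual chain of cylinders along a geodesic gives
\begin{equation}\label{eq:chain}
 u(y,s)\leq\exp\!\left(C+C\,\frac{d(x,y)^2}{t-s}\right)u(x,t)
\end{equation}
for global nonnegative solutions and $0<s<t\leq4s$. For solutions defined on $(-\infty,T)$, it holds for all $s<t$.

The central argument needs only a small part of \eqref{eq:PHI}. We say that a function $w$ has property \eqref{H} if
\begin{equation}\tag{H}\label{H}
 w\left(y,s-\tfrac12\rho^2\right)\leq Hw(y,s)
\end{equation}
for every cylinder $Q_\rho(y,s)$ on which $w$ is defined and nonnegative.

\subsection{Equations with measurable coefficients}

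A solution of \eqref{eq:div} is a continuous local weak solution. A solution of \eqref{eq:nondiv} is a continuous function in $W^{2,1}_{n+1,\mathrm{loc}}$ satisfying the equation almost everywhere. We also allow continuous viscosity solutions of \eqref{eq:nondiv} when $F$ is continuous and satisfies the structure condition~\cite[(3.14)]{CIL}. That condition holds when $F$ is independent of $x$, and for Isaacs operators with uniformly Lipschitz coefficients. Its modulus does not enter our constants.

\begin{lemma}\label{lem:differences}
Let $u$ solve \eqref{eq:div} or \eqref{eq:nondiv}, and let $a,b\geq0$ and $\delta>0$. Then $w=au-bS_\delta u$ satisfies \eqref{eq:PHI} on every cylinder where it is defined and nonnegative, with $H=H(n,\lambda,\Lambda)$. Moreover, for some $\vartheta\in(0,1)$,
\begin{equation}\label{eq:holder}
 |u(y,s)-u(x,s)|\leq C\left(\frac{|x-y|}{\rho}\right)^{\vartheta}
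 \sup_{Q_\rho(x,s)}|u|\quad\text{if }|x-y|\leq\frac\rho2.
\end{equation}
\end{lemma}

\begin{proof}
Both $u_1=au$ and $u_2=bS_\delta u$ are solutions. For \eqref{eq:div}, we have $w_t=\dv V$ with $\langle V,Dw\rangle\geq\lambda|Dw|^2$ and $|V|\leq\Lambda|Dw|$. The Harnack and H\"older estimates for this structure are in~\cite{Mos,AS}.

For \eqref{eq:nondiv}, ellipticity gives
\[
 \mathcal M^-(D^2w)\leq w_t\leq\mathcal M^+(D^2w),
\]
where $\mathcal M^\pm$ are the Pucci operators with constants $\lambda,\Lambda$. This is immediate for strong solutions. In the viscosity case, let $\varphi$ touch $w$ strictly from above, and maximize
\[
 u_1(x,t)-u_2(y,s)-\varphi(x,t)-\frac{|x-y|^2+(t-s)^2}{2\varepsilon}.
\]
The maximum principle for semicontinuous functions~\cite[Theorem~3.2]{CIL} gives matrices $X,Y$ with
\[
 \varphi_t\leq F(x,D^2\varphi+X)-F(y,Y)
 \leq\mathcal M^+(D^2\varphi)+F(x,X)-F(y,Y).
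\]
The structure condition bounds the last difference by a quantity tending to zero with $\varepsilon$. Lower tests are symmetric. The Harnack and H\"older estimates for the Pucci inequalities are in~\cite{KS,Wan}.
\end{proof}

\subsection{Manifolds}

In the setting of Theorem~\ref{thm:char}, weak solutions of $u_t=Lu$ are smooth. Conditions \eqref{D} and \eqref{P} together are equivalent to \eqref{eq:PHI} at all scales~\cite{Gri,SC92,Stu}. They imply $P_t1=1$ and
\begin{equation}\label{eq:gauss}
 \frac{c}{V(x,\sqrt t)}\,e^{-Cd(x,y)^2/t}\leq p_t(x,y)
 \leq\frac{C}{V(x,\sqrt t)}\,e^{-cd(x,y)^2/t},
\end{equation}
where $V(x,r)=\mu(B_r(x))$. The same bounds hold for $\dv(a(x)D)$ on $\R^n$~\cite{Aro}. In both settings, solutions are smooth in $t$ and their time derivatives are again solutions.

Let $\|f\|_B$ be the $L^2$ norm with respect to the normalized measure on $B$. Under \eqref{D} and \eqref{P}, Moser's mean value inequality gives $\sup_{B_{3r/4}}|h|\leq C\|h\|_{B_r}$ for harmonic $h$. We also have
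\begin{equation}\label{eq:dirichlet}
 \|f\|_{B_r}\leq Cr\|\nabla f\|_{B_r}\quad\text{for }f\in H_0^1(B_r).
\end{equation}
Indeed, since $M$ is noncompact, $B_{3r}\setminus B_r$ contains a ball of radius $r$, and one applies \eqref{P} on $B_{3r}$.

\subsection{H\"ormander vector fields}

Let $L$ be as in \eqref{eq:hormander}. For $y$ in a compact set and $\rho\leq r_0$, nonnegative solutions on $Q_\rho(y,s)$ satisfy
\begin{equation}\label{eq:subelliptic}
 |X_{i_1}\cdots X_{i_k}\partial_t^lw|\leq C_{k,l}\,\rho^{-k-2l}\,w(y,s)
\end{equation}
on the set in \eqref{eq:PHI}, for all $k,l\geq0$. See~\cite[Chapter~V]{VSC} and~\cite{KuS}. On a Carnot group, translations and dilations extend this to all $y$ and $\rho$.

We also use the lifting and approximation theorem of Rothschild and Stein~\cite{RS}. Near any point, the $X_i$ are the projections of H\"ormander vector fields $\widetilde X_i$ on a manifold of larger dimension, with the following property. There are a Carnot group $\G$, with horizontal generators $Y_i$ and dilations $D_\varepsilon$, and charts $\Theta_x$ into $\G$ sending $x$ to the identity $e$. The push-forward of $\varepsilon\widetilde X_i$ by $D_{1/\varepsilon}\circ\Theta_x$ tends to $Y_i$ in $C^\infty_{\mathrm{loc}}(\G)$ as $\varepsilon\to0$. The preimage of a bounded set under this map lies within distance $O(\varepsilon)$ of $x$. Both statements are locally uniform in $x$.

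\section{Monotonicity in time}\label{sec:time}

The following result is the basis of the paper. It involves no equation and no regularity.

\begin{theorem}\label{thm:core}
Let $u$ be a positive function on a cylinder $Q_r(z_0)$ over a metric space. Suppose that $u$ and all the functions $au-S_\delta u$, for $a,\delta>0$, have property \eqref{H}. Then, with $K=10^3H^3$,
\[
 S_\delta u(z_0)\leq\left(1+\frac{K\delta}{r^2}\right)u(z_0)
 \quad\text{for }0<\delta\leq\frac{r^2}{8}.
\]
\end{theorem}

\begin{proof}
Fix $\delta$, and set
\[
 m=\frac{S_\delta u}{u}-1,\qquad\eta=\frac1{2H}.
\]
Property \eqref{H} for $u$, with $\rho=\sqrt{2\delta}\leq r/2$, gives $m\leq H-1$ on $Q_{r/2}(z_0)$. Suppose that $m(z_0)>K\delta/r^2$.

We first select a point where $m$ is almost maximal. Given $z_j$, put
\[
 \rho_j=\left(\frac{6H\delta}{m(z_j)}\right)^{1/2}.
\]
If $Q_{\rho_j}(z_j)$ contains a point where $m>(1+\eta)m(z_j)$, call it $z_{j+1}$. Since $1-(1+\eta)^{-1/2}\geq\eta/3$, we have
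\[
 \sum_j\rho_j\leq r\left(\frac{6H}{K}\right)^{1/2}\sum_j(1+\eta)^{-j/2}
 \leq6Hr\left(\frac{6H}{K}\right)^{1/2}\leq\frac r2.
\]
Thus all these cylinders lie in $Q_{r/2}(z_0)$. As $m$ is bounded there, the process stops. We obtain a point $z=(y,s)$ with $m_*=m(z)\in(0,H)$, such that
\[
 m\leq(1+\eta)m_*\quad\text{on }Q_\rho(z),\qquad\rho^2=\frac{6H\delta}{m_*}.
\]

The function
\[
 w=\bigl(1+(1+\eta)m_*\bigr)u-S_\delta u
\]
is therefore nonnegative on $Q_\rho(z)$, and $w(z)=\eta m_*u(z)$. Let $J=\lfloor3H/m_*\rfloor$ and $a_j=u(y,s-j\delta)/u(z)$. For $1\leq j\leq J$ we have $2j\delta\leq\rho^2$. Applying \eqref{H} to $w$ and to $u$ on $Q_{\sqrt{2j\delta}}(z)$ gives
\[
 w(y,s-j\delta)\leq\frac{m_*}{2}\,u(z),\qquad a_j\leq H.
\]
Both inequalities also hold for $j=0$. The first one implies
\[
 a_{j+1}\geq(1+m_*)a_j-\frac{m_*}{2}.
\]
Since $a_0=1$, induction gives $a_j\geq1+jm_*/2$. Hence
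\[
 a_J\geq1+\frac{3H-m_*}{2}>H,
\]
which contradicts the second inequality.
\end{proof}

Consider a linear equation with time-independent coefficients, which has the constants as solutions and whose solutions have property \eqref{H}. Apply the theorem to $u+\varepsilon$, and let $\delta$ and $\varepsilon$ tend to zero. We find that every nonnegative solution on $Q_r(x,t)$ satisfies
\begin{equation}\label{eq:linear-time}
 u_t+\frac{K}{r^2}\,u\geq0\quad\text{at }(x,t).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
By Lemma~\ref{lem:differences}, Theorem~\ref{thm:core} applies on $Q_r(x,t)$ with $r=\min\{R,\sqrt t\}$. For $\delta\leq r^2/8$, it gives
\[
 u(x,t-\delta)\leq\left(1+K\delta\left(\frac1t+\frac1{R^2}\right)\right)u(x,t).
\]
Multiply these inequalities over a partition of $[s,t]$ and let the mesh tend to zero. This proves the monotonicity with $\beta=K$.

Now let $\Omega=\R^n$, and assume first that $t\leq2s$. If $\xi\geq1/8$, then \eqref{eq:rough-harnack} follows from \eqref{eq:chain}. If $\xi<1/8$, put $\rho=\sqrt{t-s}/4$. By \eqref{eq:chain}, $u\leq Cu(x,t)$ on $Q_\rho(x,s)$. The H\"older estimate \eqref{eq:holder} and the monotonicity yield
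\[
 u(y,s)\leq u(x,s)+C\xi^\vartheta u(x,t)
 \leq\left(\frac ts\right)^\beta e^{C\xi^\vartheta}u(x,t).
\]
If $t>2s$, use the monotonicity at $y$ from $s$ to $t/2$, and the preceding case from $t/2$ to $t$.
\end{proof}

For global solutions there is a second proof, which gives a much better constant. It is based on a case of Newton's identities between complete symmetric functions and power sums. Define $c_N$ by $\sum_{N\geq0}c_N\zeta^N=(1-\zeta)^{-H}$, put $c_{-1}=0$, and set
\[
 E_N=c_N-c_{N-1}S
\]
for an indeterminate $S$. Then $\sum_NE_N\zeta^N=(1-S\zeta)(1-\zeta)^{-H}$. Logarithmic differentiation in $\zeta$ gives, for $N\geq1$,
\begin{equation}\label{eq:newton}
 NE_N=\sum_{m=1}^N(H-S^m)E_{N-m},
 \qquad\frac{c_N}{c_{N-1}}=1+\frac{H-1}{N}.
\end{equation}

\begin{proposition}\label{prop:explicit}
Let $M$ be any set, let $u\geq0$ be a function on $M\times(0,T)$, and let $\theta>0$. Suppose that whenever $w=au-bS_\delta u$, with $a,b\geq0$, is defined and nonnegative on $M\times(\tau,T)$, it satisfies
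\[
 w(x,s)\leq Hw(x,t)\quad\text{for }0<t-s<\theta(s-\tau).
\]
Then $t^\beta u(x,t)$ is nondecreasing in $t$, where $\beta=(H-1)(1+1/\theta)$.
\end{proposition}

\begin{proof}
Take $S=S_\delta$ and $\delta'=(1+1/\theta)\delta$. We claim that $E_Nu\geq0$ for $t>N\delta'$. This is clear for $N=0$. If it holds for $N-m$, the hypothesis with $\tau=(N-m)\delta'$ gives $(H-S^m)E_{N-m}u\geq0$ for $t>N\delta'$. The claim follows by induction from \eqref{eq:newton}. Thus
\[
 u(x,t-\delta)\leq\left(1+\frac{H-1}{N}\right)u(x,t)\quad\text{for }t>N\delta'.
\]
At each step of a uniform partition, choose $N$ as large as possible. Multiplying and letting $\delta\to0$ completes the proof.
\end{proof}

For example, if a positive semigroup satisfies $P_t\leq HP_{2t}$ for all $t>0$, then $t^{2(H-1)}P_t$ is nondecreasing. For the heat equation on $\R^n$, one may take $H=(1+\theta)^{n/2}$, and $\beta$ tends to the sharp value $n/2$ as $\theta\to0$.

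\section{The time derivative of the heat kernel}\label{sec:kernel}

In this section the equation is one of the two linear equations in Theorem~\ref{thm:kernel}, and $M$ denotes the underlying space. By \eqref{eq:linear-time}, every nonnegative solution on $M\times(\tau,T)$ satisfies
\begin{equation}\label{eq:global-time}
 (t-\tau)u_t\geq-Ku.
\end{equation}
Iterating this inequality shows that $\log u$ is almost convex in time. The argument is a finite version of Bernstein's theorem on absolutely monotone functions.

\begin{proposition}\label{prop:convex}
There is $\gamma=\gamma(K)$ with the following property. If $u$ is a positive solution on $M\times(0,T)$ and
\[
 q=t\,\partial_t\log u+K+1,
\]
then $q\geq1$ and $t^\gamma q(x,t)$ is nondecreasing in $t$.
\end{proposition}

\begin{proof}
The first assertion is \eqref{eq:global-time}. Put $v=\log u$. It suffices to prove $t^2v_{tt}\geq-Cq$, because $tq_t=tv_t+t^2v_{tt}$. After scaling time, we may work at a point $(x,1)$. Set
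\[
 k=\lceil q(x,1)\rceil+1,\qquad b=2K(k+1).
\]
By induction and \eqref{eq:global-time}, $(\partial_t+b)^ju$ is a nonnegative solution for $t\geq j/(2k+2)$ and $j\geq1$. Hence $f(t)=e^{bt}u(x,t)$ satisfies $f^{(j)}\geq0$ for $t\geq1/2$ and $0\leq j\leq k+1$.

Taylor's formula at $1/2$ now expresses $f$ as a nonnegative superposition of the functions
\[
 (t-\tfrac12)^j\quad(0\leq j\leq k),
 \qquad(t-s)_+^k\quad(s\geq\tfrac12).
\]
Let $\varphi$ be one of them with $\varphi(1)>0$, and write $\ell=\varphi'(1)/\varphi(1)\geq0$. Then $\varphi''(1)/\varphi(1)$ equals $\ell^2-2\ell$ in the first case and $(1-1/k)\ell^2$ in the second. For every real $\kappa$, both cases give
\[
 \varphi''-2\kappa\varphi'+\kappa^2\varphi
 \geq-2\varphi'-\frac{\kappa^2}{k-1}\,\varphi
 \quad\text{at }t=1.
\]
This inequality is linear in $\varphi$, so it holds for $f$. Choose $\kappa=f'(1)/f(1)=b+v_t$. Then $0\leq\kappa\leq Cq$ and $k-1\geq q$, so
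\[
 v_{tt}=\frac{f''}{f}-\kappa^2\geq-2\kappa-\frac{\kappa^2}{k-1}\geq-Cq.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
Apply Proposition~\ref{prop:convex} to $u(t)=p_t(x,y)$, and write $d=d(x,y)$. Since $q(s)\geq2^{-\gamma}q(t)$ for $t\leq s\leq2t$,
\[
 cq(t)-C\leq\int_t^{2t}\bigl(q(s)-K-1\bigr)\frac{ds}{s}
 =\log\frac{u(2t)}{u(t)}\leq C+C\,\frac{d^2}{t}.
\]
The last step uses \eqref{eq:gauss}. This proves the upper bound.

By \eqref{eq:gauss} and doubling, we can fix $\varepsilon\in(0,1)$ so small that
\[
 \log\frac{u(t)}{u(\varepsilon t)}\geq\frac{d^2}{t}-C.
\]
On the other hand,
\[
 \log\frac{u(t)}{u(\varepsilon t)}
 \leq\int_{\varepsilon t}^tq(s)\,\frac{ds}{s}
 \leq\varepsilon^{-\gamma}\log\frac1\varepsilon\cdot q(t).
\]
This proves the lower bound.
\end{proof}

\section{Gradient estimates on manifolds}\label{sec:gradient}

We first show that a gradient estimate with a time lag implies the Li-Yau estimate. The lemma applies both to the operator of Theorem~\ref{thm:char} and to \eqref{eq:hormander}.

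\begin{lemma}\label{lem:gradient}
Suppose that, for every cylinder $Q_\rho(y,s)\subset Q_r(x,t)$, the nonnegative solutions of $w_t=Lw$ on $Q_\rho(y,s)$ satisfy \eqref{H} and
\begin{equation}\label{eq:lag}
 |\nabla w|\left(y,s-\tfrac12\rho^2\right)\leq\frac H\rho\,w(y,s).
\end{equation}
Let $u$ be a positive solution on $Q_r(x,t)$, and put $b=4K/r^2$. Then $w=u_t+bu$ is nonnegative on $Q_{r/2}(x,t)$, and
\begin{equation}\label{eq:increment}
 \bigl|\nabla u(x,t)-e^{-bh}\nabla u(x,t-h)\bigr|\leq H\sqrt{2h}\,w(x,t)
 \quad\text{for }0<h\leq\frac{r^2}{8}.
\end{equation}
Moreover, \eqref{eq:LY} holds with $\alpha=4H^2$ and $\beta=16H^2(K+1)$.
\end{lemma}

\begin{proof}
The function $w$ is a solution, and it is nonnegative on $Q_{r/2}(x,t)$ by \eqref{eq:linear-time}. We have
\[
 \nabla u(x,t)-e^{-bh}\nabla u(x,t-h)
 =\int_0^he^{-b\sigma}\nabla w(x,t-\sigma)\,d\sigma.
\]
By \eqref{eq:lag} with $\rho=\sqrt{2\sigma}$, the integrand has norm at most $H(2\sigma)^{-1/2}w(x,t)$. This proves \eqref{eq:increment}. Applying \eqref{eq:lag} to $u$ as well, we obtain
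\[
 |\nabla u|\leq H\left(\frac{u}{\sqrt{2h}}+\sqrt{2h}\,w\right)\quad\text{at }(x,t).
\]
The choice $2h=u/(w+4u/r^2)$ is admissible. It gives
\[
 |\nabla u|^2\leq4H^2u\left(w+\frac{4u}{r^2}\right),
\]
which is \eqref{eq:LY}.
\end{proof}

The next lemma derives \eqref{eq:lag} from the estimate for harmonic functions. It uses the standard method of harmonic replacement on dyadic balls; compare~\cite{CJKS}.

\begin{lemma}\label{lem:lag}
If \eqref{D}, \eqref{P}, and \eqref{CY} hold, then \eqref{eq:lag} holds at all scales for some $H$.
\end{lemma}

\begin{proof}
Let $w\geq0$ be a solution on $Q_\rho(y,s)$. Put $W=w(y,s)$, $\tau=s-\rho^2/2$, and $b=4K/\rho^2$. On the set in \eqref{eq:PHI}, we have $w\leq CW$, and $\widetilde w=w_t+bw\geq0$ by \eqref{eq:linear-time}. For $y'\in B_{\rho/4}(y)$ and $0<\sigma<\rho^2/32$, property \eqref{H} gives
\[
 \widetilde w(y',\tau)\leq H\widetilde w(y',\tau+\sigma).
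\]
Averaging in $\sigma$ yields $\widetilde w(y',\tau)\leq CW/\rho^2$. Thus $f=w(\cdot,\tau)$ satisfies
\[
 |f|\leq CW,\qquad|Lf|\leq\frac{CW}{\rho^2}\quad\text{on }B_{\rho/4}(y).
\]

Let $r_k=2^{-k}\rho/4$ and $B^k=B_{r_k}(y)$. Let $h_k$ be harmonic in $B^k$, with $f-h_k\in H_0^1(B^k)$. The energy identity and \eqref{eq:dirichlet} give
\begin{equation}\label{eq:replacement}
 \|f-h_k\|_{B^k}+r_k\|\nabla(f-h_k)\|_{B^k}\leq\frac{CWr_k^2}{\rho^2}.
\end{equation}
For a harmonic function $h$ on $B_r$, add a constant to make it positive on $B_{3r/4}$. Then \eqref{CY} and the mean value inequality give $\sup_{B_{r/2}}|\nabla h|\leq Cr^{-1}\|h\|_{B_r}$. Consequently,
\[
 \sup_{B^1}|\nabla h_0|\leq\frac{CW}{\rho},\qquad
 \sup_{B^{k+2}}|\nabla(h_{k+1}-h_k)|\leq\frac{CWr_k}{\rho^2}.
\]
Summation shows that $\sup_{B^{k+1}}|\nabla h_k|\leq CW/\rho$ for all $k$. By \eqref{eq:replacement} and doubling, $\|\nabla f\|_{B^{k+1}}\leq CW/\rho$. Letting $k\to\infty$ gives $|\nabla f(y)|\leq CW/\rho$.
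\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Assume (i). Integration along geodesics gives \eqref{eq:PHI}, and hence \eqref{D} and \eqref{P}. Applying \eqref{eq:LY} to stationary solutions gives \eqref{CY}. Thus (i) implies (ii). Lemmas~\ref{lem:gradient} and~\ref{lem:lag} prove the converse.

If (iii) holds, then $|\nabla P_tf|^2\leq C^2P_t|\nabla f|^2$. By the theorem of~\cite{CJKS} recalled in the Introduction, $\sup_{B_r}|\nabla h|\leq Cr^{-1}\sup_{B_{2r}}|h|$ for harmonic $h$. Together with the Harnack inequality, this gives \eqref{CY}.

It remains to deduce \eqref{eq:BE} from (i) and (ii). As in~\cite{BBBC}, we reduce it to a weighted $L^1$ Poincar\'e inequality. The hypotheses are scale invariant, so we take $t=1$. Fix $x$, and write
\[
 p(y)=p_1(x,y),\qquad\varrho(y)=1+d(x,y),\qquad V=V(x,1).
\]
Integrals over subsets of $M$ are taken with respect to $\mu$. Theorem~\ref{thm:kernel} and \eqref{eq:LY}, applied in either variable, give
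\begin{equation}\label{eq:log-gradient}
 |\nabla_xp_1(x,y)|+|\nabla p(y)|\leq C\varrho p,
 \qquad Lp\geq(c\varrho^2-C)p.
\end{equation}

\smallskip
\noindent\emph{The estimate at infinity.}
Let $g=|f-m|$, where $m$ is a constant. Gaussian decay permits integration by parts, and $|\nabla\varrho|\leq1$. Hence
\begin{align*}
 \int g\left(c\varrho-\frac C\varrho\right)p
 \leq\int\frac g\varrho\,Lp
 &\leq\int\frac{|\nabla f||\nabla p|}{\varrho}+\int\frac{g|\nabla p|}{\varrho^2}\\
 &\leq C\int|\nabla f|\,p+C\int\frac{gp}{\varrho}.
\end{align*}
The terms with $1/\varrho$ can be absorbed outside a ball $B=B_R(x)$, where $R\geq1$ depends only on the constants. Therefore
\begin{equation}\label{eq:hardy}
 \int|f-m|\,\varrho p\leq C\int|\nabla f|\,p+\frac CV\int_B|f-m|.
\end{equation}

\smallskip
\noindent\emph{The estimate on $B$.}
We adapt an argument of Ledoux~\cite{Led}. Let $0\leq\Phi\leq1$ be smooth and constant outside a compact set, and put $\varphi_\sigma=P_\sigma(\Phi1_B)$. By \eqref{eq:log-gradient} at scale $\sqrt\sigma$, \eqref{eq:gauss}, and doubling,
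\[
 |\nabla\varphi_\sigma(y)|\leq C\sigma^{-1/2}e^{-c\dist(y,B)^2/\sigma}.
\]
The lower bound in \eqref{eq:gauss} lets us fix $s\in(0,1)$ such that the right-hand side is at most $C\sigma^{-1/2}Vp(y)$ for all $\sigma\leq s$. Thus
\[
 \int(1-\Phi)\varphi_s-\int_B(1-\Phi)\Phi
 =\int_0^s\!\int\langle\nabla\Phi,\nabla\varphi_\sigma\rangle\,d\sigma
 \leq CV\int|\nabla\Phi|\,p.
\]
Since $p_s\geq c/V$ on $B\times B$, it follows that
\[
 \frac cV\int_B\!\int_B\bigl(1-\Phi(y)\bigr)\Phi(z)
 \leq\int_B(1-\Phi)\Phi+CV\int|\nabla\Phi|\,p.
\]
Take $\Phi=\chi((f-\tau)/\varepsilon)$, where $\chi$ is smooth and nondecreasing, equal to $0$ on $(-\infty,0]$, and equal to $1$ on $[1,\infty)$. Integrate over $\tau\in\R$. Pointwise,
\[
 \int|\nabla\Phi|\,d\tau=|\nabla f|,\qquad\int(1-\Phi)\Phi\,d\tau\leq\varepsilon.
\]
Letting $\varepsilon\to0$, we obtain
\[
 \frac1{V^2}\int_B\!\int_B\bigl(f(z)-f(y)\bigr)_+\leq C\int|\nabla f|\,p.
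\]
For $m=f_B$, the last term in \eqref{eq:hardy} is therefore at most $C\int|\nabla f|\,p$.

Finally, $P_11=1$ and \eqref{eq:log-gradient} give
\[
 |\nabla P_1f(x)|\leq\int|\nabla_xp_1(x,\cdot)|\,|f-m|
 \leq C\int|f-m|\,\varrho p\leq CP_1|\nabla f|(x).\qedhere
\]
\end{proof}

\section{H\"ormander vector fields}\label{sec:hormander}

Lemma~\ref{lem:gradient} and \eqref{eq:subelliptic} already give \eqref{eq:LY} for some $\alpha$. To reach every $\alpha>1$, we blow up and use a Liouville theorem in the spirit of Margulis~\cite{Mar}; see also~\cite{KPP}. We include a proof based on \eqref{eq:newton}.

\begin{lemma}\label{lem:ancient}
Let $\G$ be a Carnot group, and let $U\geq0$ solve $U_t=\sum_iY_i^2U$ on $\G\times(-\infty,0)$. Then $|\nabla U|^2\leq UU_t$.
\end{lemma}

\begin{proof}
We use induction on the step $k$. For $k=1$, apply the sharp Euclidean Li-Yau inequality~\cite{LY} on $(\tau,0)$ and let $\tau\to-\infty$.

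Let $k\geq2$, and let $z$ be the exponential of an element of the top layer. Then $z$ is central, and
\[
 d(x,xz^m)=m^{1/k}d(e,z)\leq m^{1/2}d(e,z).
\]
For $h>0$, the operator $SU(x,t)=U(xz,t-h)$ maps solutions to solutions. By \eqref{eq:chain}, every nonnegative ancient solution satisfies $S^mU\leq HU$ for all $m\geq1$, where
\[
 H=\exp\!\left(C+C\,\frac{d(e,z)^2}{h}\right).
\]
Thus each operator $H-S^m$ preserves the cone of nonnegative ancient solutions. By \eqref{eq:newton}, so does each $E_N$. Letting $N\to\infty$ gives $SU\leq U$.

Now let $h\to0$, and apply the result to both $z$ and $z^{-1}$. We find $U(xz,t)=U(x,t)$. Hence $U$ descends to the quotient of $\G$ by its top layer, which is a Carnot group of step $k-1$ with the same horizontal generators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hormander}]
The statement is local. Solutions lift to solutions with the same gradient norm, and the projection does not increase distances. We may therefore replace the $X_i$ by their Rothschild-Stein lifts. Fix $r_0$ and $H$ such that \eqref{H}, \eqref{eq:lag}, and \eqref{eq:subelliptic} hold on all cylinders contained in $Q_{r_0}(x,0)$, for $x\in\mathcal K$.

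Suppose that the theorem fails for some $\alpha>1$. Then there are $x_j\in\mathcal K$, $r_j\leq r_0$, and positive solutions $u_j$ on $Q_{r_j}(x_j,0)$ such that
\[
 u_j=1,\qquad|\nabla u_j|^2-\alpha\,\partial_tu_j>\frac{j}{r_j^2}
 \quad\text{at }(x_j,0).
\]
By \eqref{eq:linear-time}, $R_j=r_j|\nabla u_j(x_j,0)|$ tends to infinity. Put $\varepsilon_j=r_j/R_j$, so that $\varepsilon_j\to0$, and define
\[
 U_j(g,t)=u_j\bigl(\Theta_{x_j}^{-1}(D_{\varepsilon_j}g),\,\varepsilon_j^2t\bigr).
\]
With gradients taken along the rescaled vector fields,
\begin{equation}\label{eq:normalization}
 U_j=1,\qquad|\nabla U_j|=1,\qquad\partial_tU_j\leq\frac1\alpha
 \quad\text{at }(e,0).
\end{equation}

A chain of Harnack inequalities and \eqref{eq:subelliptic} bound all derivatives of $U_j$ along the rescaled fields and in time, on compact subsets of $\G\times(-\infty,0)$. These fields converge smoothly to the $Y_i$, whose brackets span, and the rescaled drift tends to zero. A subsequence of $U_j$ therefore converges smoothly to a nonnegative ancient solution $U$ on $\G$.

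Convergence need not hold at $t=0$, so we transfer \eqref{eq:normalization} to an earlier time. Fix $h>0$. Put $b_j=4K/R_j^2$ and $W_j=\partial_tU_j+b_jU_j$. Both $U_j$ and $W_j$ are nonnegative solutions on a rescaled cylinder of radius $R_j/2$. For large $j$, apply \eqref{eq:linear-time} to them along $\{e\}\times[-h,0]$, with radius $R_j/4$. This gives
\[
 U_j(e,-h)\leq e^{4b_jh},\qquad
 W_j(e,-h)\leq e^{4b_jh}\left(\frac1\alpha+b_j\right).
\]
Also, \eqref{eq:increment} gives
\[
 |\nabla U_j(e,-h)|\geq1-H\sqrt{2h}\left(\frac1\alpha+b_j\right).
\]
Since $b_j\to0$, the limit satisfies
\[
 U\leq1,\qquad U_t\leq\frac1\alpha,\qquad|\nabla U|\geq1-H\sqrt{2h}
 \quad\text{at }(e,-h).
\]
By Lemma~\ref{lem:ancient}, $(1-H\sqrt{2h})^2\leq1/\alpha$ for all small $h$. This is impossible because $\alpha>1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:carnot}]
Apply Theorem~\ref{thm:hormander} with $\mathcal K=\{e\}$. Left translations and dilations extend \eqref{eq:LY} to all cylinders, with the same constants. The choice $r=\sqrt t$ gives the differential inequality. Along a minimizing horizontal curve $\gamma$ of constant speed from $(y,s)$ to $(x,t)$, it yields
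\[
 \frac{d}{d\tau}\log u(\gamma(\tau),\tau)
 \geq-\frac\alpha4|\dot\gamma|^2-\frac{\beta}{\alpha\tau}.
\]
Integration proves the Harnack inequality. Finally, statement (i) of Theorem~\ref{thm:char} holds on $\G$, and so does \eqref{eq:BE}.
\end{proof}

\end{document}
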